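\documentclass[10pt]{amsart}
\usepackage{mathtools,amssymb}
\usepackage{enumitem}
\usepackage[a4paper,left=3.2cm,right=3.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Alp}{Alp}
\DeclareMathOperator{\IBr}{IBr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\stmod}{stmod}
\DeclareMathOperator{\StMod}{StMod}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\Loc}{Loc}
\newcommand{\F}{\mathbb F}
\newcommand{\Orb}{\mathcal O}
\newcommand{\tH}{\widehat H}
\renewcommand{\leq}{\leqslant}
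\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\title[Alperin weights and the stable module category]
{On Alperin weights and separable rings in the stable module category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the stable module category of a finite group in
characteristic $p$, regarded as a tensor triangulated category, determines
the orbit category of nontrivial $p$-subgroups, the isomorphism types of
these subgroups, and the Alperin weights of every block of positive defect.
Together with the recently announced proof of the blockwise Alperin weight
conjecture, this gives the Auslander--Reiten conjecture on simple modules
for tensor equivalences, block by block and at every prime.
The main step is a classification of the commutative separable rings in the
stable module category of an arbitrary finite group. It answers a question
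of Balmer: for a $p$-group every such ring is a permutation ring, while for
general finite groups this is false.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let
$b$ be a block of $kG$ for a finite group $G$. Write $\Alp(b)$ for the set
of conjugacy classes of weights of $b$. Alperin \cite{Alperin1987}
conjectured that $|\IBr(b)|=|\Alp(b)|$. Zhang \cite{Zhang2026} verified the
inductive form of this conjecture for the simple groups of types
$\mathsf B$ and $\mathsf C$ and for the sporadic groups, and a proof of the
numerical equality for all blocks has since been announced in
\cite{OpenAI2026}.

This equality compares two objects of different kinds, since weights are
defined through subgroups of $G$. It is natural to ask whether the local
side can be reconstructed from representation theory. The relevant category
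is the stable module category $\stmod(kG)$. Indeed, the Auslander--Reiten
conjecture \cite[p.~409]{ARS1995} predicts that a stable equivalence
preserves the number of nonprojective simple modules. For blocks satisfying
Alperin's conjecture, this says that it preserves the number of weights.
In this paper we reconstruct the weights themselves, and the local
structure from which they are defined, from $\stmod(kG)$ and its tensor
product.

By a \emph{tensor equivalence} we mean an exact symmetric monoidal
equivalence of triangulated categories. It need not be $k$-linear or of
Morita type. Let $\Orb(G)$ be the category of $G$-sets $G/Q$, where $Q$ is a
\emph{nontrivial} $p$-subgroup of $G$. For a finite $G$-set $Y$, let $k(Y)$
be the ring of functions $Y\to k$. We call it a \emph{permutation ring}.

\begin{theorem}\label{thm:main}
Let $G$ and $G'$ be finite groups, and let
$F\colon\stmod(kG)\to\stmod(kG')$ be a tensor equivalence.
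\begin{enumerate}[label=\textup{(\roman*)}]
\item The functor $F$ induces an equivalence $\Orb(G)\to\Orb(G')$,
$G/Q\mapsto G'/Q'$, such that $F(k(G/Q))\cong k(G'/Q')$ as rings.
\item For corresponding subgroups we have $Q\cong Q'$ and
$N_G(Q)/Q\cong N_{G'}(Q')/Q'$. In particular, $G$ and $G'$ have isomorphic
Sylow $p$-subgroups.
\item The functor $F$ induces a bijection $b\mapsto b'$ between the blocks
of positive defect. It sends the Green correspondents of the weights of $b$
to those of the weights of $b'$, and so gives a bijection
$\Alp(b)\to\Alp(b')$.
\end{enumerate}
\end{theorem}

The tensor product is needed for (ii), since there are nonisomorphic
$2$-groups with isomorphic group algebras in characteristic $2$
\cite{GMdR2022}. On the other hand, $G$ itself cannot be recovered, since
restriction to a strongly $p$-embedded subgroup is a tensor equivalence.

In place of Tannaka duality we use the commutative separable rings in
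$\stmod(kG)$. Balmer \cite{Balmer2015} showed that restriction to a
subgroup $H$ is extension of scalars to the separable ring $k(G/H)$, and
asked whether every commutative separable ring in $\stmod(kG)$ is a
permutation ring. Balmer and Carlson \cite{BalmerCarlson2018} proved this
for cyclic $p$-groups. Mathew \cite{Mathew2016} determined the finite
covers of the stable category of any finite group. Naumann and Pol
\cite{NaumannPol2024} identified these with the separable rings of locally
constant finite degree, and classified the separable rings for groups of
$p$-rank one. In higher rank the degree need not be locally constant, and
we know of no earlier classification in that case.

A contravariant functor $X$ on $\Orb(G)$ with values in sets consists of
sets $X(Q)$, restriction maps $x\mapsto x|_T$ for $1\neq T\leq Q$, and
conjugation maps $X(Q)\to X(gQg^{-1})$, $x\mapsto gx$. We call $X$ a
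\emph{local $G$-set} if its values are finite and restriction gives a
bijection
\begin{equation}\label{eq:local}
 X(P)\longrightarrow X(Q)^{P}
 \qquad\text{whenever } 1\neq Q\trianglelefteq P
 \text{ are $p$-subgroups of }G.
\end{equation}
For a commutative separable ring $A$ in $\stmod(kG)$, let $X_A(Q)$ be the
set of ring morphisms $A\to k(G/Q)$.

\begin{theorem}\label{thm:classification}
Let $G$ be a finite group.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The functor $A\mapsto X_A$ is an anti-equivalence from the category
of commutative separable rings in $\stmod(kG)$ to the category of local
$G$-sets.
\item If $G$ is a $p$-group, then every commutative separable ring in
$\stmod(kG)$ is isomorphic to a permutation ring.
\item The conclusion of \textup{(ii)} fails for $p=2$ and a group of order
$108$.
\end{enumerate}
\end{theorem}

The essential case is that of an elementary abelian group. By a theorem of
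Ramzi \cite{Ramzi2023}, a commutative separable ring is coherently
commutative, so its Tate cohomology carries Steenrod operations. Serre's
description of invariant ideals \cite{Serre1965} then shows that a nonzero
separable ring is detected on a subgroup of order $p$. This is far from
true for modules. The group acts on the finite set attached to each
subgroup of order $p$. A nontrivial orbit splits off a permutation ring by
transfer. If all orbits are trivial, we show that the ring is a finite
cover, and Mathew's theorem applies.

Neither theorem uses Alperin's conjecture or the classification of finite
simple groups. Part (iii) of Theorem~\ref{thm:main} has the following
consequence.

\begin{corollary}\label{cor:AR}
Let $b$ and $b'$ be corresponding blocks in Theorem~\ref{thm:main}. If both
satisfy Alperin's weight conjecture, then $|\IBr(b)|=|\IBr(b')|$.
\end{corollary}

By \cite[Theorem~1.1]{OpenAI2026}, which is at present a preprint, the
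hypothesis always holds. Thus a tensor equivalence preserves the number of
nonprojective simple modules. We do not prove the Auslander--Reiten
conjecture for stable equivalences that ignore the tensor product, and we
do not obtain a canonical bijection between simple modules and weights.

\section{Preliminaries}\label{sec:preliminaries}

The category $\stmod(kG)$ is a Krull--Schmidt tensor triangulated category
with unit $k$. We write $\tH^n(G,M)=\Hom(k,M[n])$ for Tate cohomology. If
$Q$ is a nontrivial $p$-group, then $\tH^0(Q,k)=k$.

From now on, a \emph{separable ring} is a commutative ring object $A$ of
$\stmod(kG)$, with multiplication $\mu$, for which there is an element
$\delta\in\tH^0(G,A\otimes A)$ satisfying
\begin{equation}\label{eq:separable}
 \mu(\delta)=1,\qquad (a\otimes1)\delta=(1\otimes a)\delta .
\end{equation}
Here and below, an identity involving a variable $a$ is an identity between
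morphisms with source $A$. If $\delta'$ also satisfies
\eqref{eq:separable}, then $\delta=\delta\delta'=\delta'$. Thus $\delta$ is
unique and idempotent, and $\mu$ identifies $\delta(A\otimes A)$ with $A$.
Permutation rings are separable. So are finite products, tensor products,
direct factors and restrictions of separable rings. We denote the category
of separable rings by $\Sep(G)$, and that of local $G$-sets by $\Loc(G)$.

By adjunction, $X_A(Q)$ is the set of ring morphisms $\Res_QA\to k$ in
$\stmod(kQ)$. Since $k$ is a field and the tensor product is the coproduct
of commutative rings,
\[
 X_{A\times B}=X_A\sqcup X_B,\qquad X_{A\otimes B}=X_A\times X_B .
\]
For a finite $G$-set $Y$, define a local $G$-set $h_Y$ by $h_Y(Q)=Y^Q$. If
$T<Q$, then $k$ is not a summand of $k(Q/T)$, so there is no ring morphism
$k(Q/T)\to k$. Hence
\begin{equation}\label{eq:permutation}
 X_{k(Y)}=h_Y .
\end{equation}

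The next two lemmas are forms of Balmer's splitting results
\cite{Balmer2014}.

\begin{lemma}\label{lem:points}
Let $A\in\Sep(G)$ and $x\in X_A(Q)$, and set
$e_x=(x\otimes1)(\delta)\in\tH^0(Q,A)$. Then $ae_x=x(a)e_x$. For
$y\in X_A(Q)$, the scalar $y(e_x)=(x\otimes y)(\delta)$ is $1$ if $y=x$ and
$0$ otherwise. Consequently $X_A(Q)$ is finite, and the restriction maps of
$X_A$ are injective.
\end{lemma}

\begin{proof}
Applying $x\otimes1$ and $x$ to the identities in \eqref{eq:separable}
gives $ae_x=x(a)e_x$ and $x(e_x)=1$. It follows that
$y(a)y(e_x)=x(a)y(e_x)$, so $y(e_x)\neq0$ implies $y=x$. The elements $e_x$
are therefore linearly independent in the finite-dimensional space
$\tH^0(Q,A)$. Finally, the scalar $(x\otimes y)(\delta)$ is unchanged by
restriction to a nontrivial subgroup of $Q$.
\end{proof}

Let $\delta_{ij}\in\tH^0(G,A^{\otimes n})$ be the element $\delta$ placed
in positions $i$ and $j$. Let $A^{[n]}$ be the direct factor of
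$A^{\otimes n}$ defined by the idempotent $\prod_{i<j}(1-\delta_{ij})$.

\begin{lemma}\label{lem:tower}
The set $X_{A^{[n]}}(Q)$ consists of the $n$-tuples of distinct elements of
$X_A(Q)$. There is an isomorphism of $A^{[n]}$-algebras
\[
 A\otimes A^{[n]}\cong\bigl(A^{[n]}\bigr)^{\times n}\times A^{[n+1]} .
\]
\end{lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:points}. Number the factors
of $A\otimes A^{\otimes n}$ from $0$ to $n$. The factor defined by
$\delta_{0i}$ is $A^{\otimes n}$, and the image of $\delta_{0j}$ in it is
$\delta_{ij}$ for $j\neq i$. Hence $\delta_{01},\dots,\delta_{0n}$ are
orthogonal in $A\otimes A^{[n]}$, and each defines a factor $A^{[n]}$. The
complementary factor is $A^{[n+1]}$.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $P$ be a $p$-group, $A\in\Sep(P)$ and $x\in X_A(Q)$. Suppose that the
morphism $h_{P/Q}\to X_A$ defined by $x$ is injective. Then
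$x\colon A\to k(P/Q)$ is the projection onto a direct factor of the ring
$A$.
\end{lemma}

\begin{proof}
Let $s\colon k(P/Q)=\Ind_Q^Pk\to A$ be adjoint to $e_x$. By the Mackey
formula,
\[
 \End(k(P/Q))=\bigoplus_{g\in Q\backslash P/Q}\tH^0(Q\cap gQg^{-1},k).
\]
The summand at $g$ is zero if $Q\cap gQg^{-1}=1$. Otherwise the
corresponding component of $x\circ s$ is $(gx)(e_x)$, computed on
$Q\cap gQg^{-1}$. By the hypothesis and Lemma~\ref{lem:points}, it is $1$
for $g\in Q$ and $0$ for $g\notin Q$. Thus $x\circ s=1$.

The composite $s\circ x$ is the transfer of the endomorphism
$a\mapsto x(a)e_x=ae_x$ of $\Res_QA$. It is therefore multiplication by
$e=\Tr_Q^P(e_x)$. Hence $e$ is idempotent and $x$ restricts to a ring
isomorphism $eA\to k(P/Q)$.
\end{proof}

We write $\StMod(kG)$ for the symmetric monoidal stable $\infty$-category
of all $kG$-modules modulo projectives \cite{Mathew2016}. The homotopy
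category of its compact objects is $\stmod(kG)$. An \emph{$E_\infty$-ring}
is a commutative algebra object of $\StMod(kG)$. We use the following
results.

\begin{theorem}[Ramzi \cite{Ramzi2023}]\label{thm:ramzi}
Every $A\in\Sep(G)$ lifts to an $E_\infty$-ring, uniquely up to a
contractible choice. For every $E_\infty$-ring $R$, the space of
$E_\infty$-morphisms $A\to R$ is discrete, and it is the set of ring
morphisms $A\to R$ in the homotopy category.
\end{theorem}

\begin{theorem}[Mathew {\cite[Section~9]{Mathew2016}}]\label{thm:mathew}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $\mathcal C$ be $\Orb(G)$, or its full subcategory on the orbits
$G/Q$ with $Q$ elementary abelian. Restriction gives a symmetric monoidal
equivalence
\[
 \StMod(kG)\simeq\lim_{G/Q\in\mathcal C^{\mathrm{op}}}\StMod(kQ).
\]
In particular, $k\simeq\lim_{\mathcal C^{\mathrm{op}}}k(G/Q)$ as
$E_\infty$-rings.
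\item Let $E$ be a nontrivial elementary abelian $p$-group, and let $A$ and
$B$ be $E_\infty$-rings in $\StMod(kE)$. Suppose that the thick tensor
ideal generated by $B$ contains $k$, and that $A\otimes B\simeq B^{\times n}$
as $B$-algebras. Then $A$ is a finite product of copies of $k$.
\end{enumerate}
\end{theorem}

In (i) we have omitted the trivial subgroup, whose stable category is zero.
In Mathew's terminology, the ring $A$ in (ii) is a finite cover, and the
conclusion holds because the Galois group of $\StMod(kE)$ is that of $k$.

\begin{theorem}[Balmer--Carlson \cite{BalmerCarlson2018}]\label{thm:cyclic}
If $C$ has order $p$, then every separable ring in $\stmod(kC)$ is
isomorphic to $k^{\times n}$ for some $n\geq0$.
\end{theorem}

\begin{lemma}[Serre {\cite[Section~2]{Serre1965}}]\label{lem:serre}
A nonzero homogeneous ideal of $\F_p[y_1,\dots,y_r]$ that is stable under
the endomorphism $y_i\mapsto y_i+y_i^p$ contains a product of nonzero
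linear forms.
\end{lemma}

\section{Elementary abelian groups}\label{sec:elementary}

Throughout this section, $E$ is an elementary abelian $p$-group of rank
$r\geq1$. We prove the following case of condition \eqref{eq:local}.

\begin{theorem}\label{thm:elementary}
Let $A\in\Sep(E)$, and let $C\leq E$ have order $p$. Then restriction gives
a bijection $X_A(E)\to X_A(C)^E$.
\end{theorem}

Let $S=k[y_1,\dots,y_r]\subseteq H^*(E,k)$ be the usual polynomial subring.
The $y_i$ form a basis of $H^1(E,\F_2)$ if $p=2$, and are the Bocksteins of
a basis of $H^1(E,\F_p)$ if $p$ is odd. For a ring $A$, the unit gives a
ring homomorphism $S\to\tH^*(E,A)$. We denote its kernel by
$\mathfrak a(A)$.

\subsection{Detection on subgroups of prime order}

\begin{proposition}\label{prop:detection}
Let $G$ be a finite group and let $A\in\Sep(G)$ be nonzero. Then
$X_A(C)\neq\varnothing$ for some subgroup $C$ of order $p$.
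\end{proposition}

\begin{proof}
By Chouinard's theorem \cite{Chouinard1976}, $A$ has nonzero restriction to
some elementary abelian $p$-subgroup $E$. Choose $E$ minimal and replace
$G$ by $E$. By Theorem~\ref{thm:cyclic}, it is enough to show that $r=1$.
Suppose that $r\geq2$.

Let $y$ be a nonzero $\F_p$-linear combination of the $y_i$. There is a
maximal subgroup $H$ of $E$ such that a nonzero scalar multiple of $y$ is
represented by an exact sequence with ends $k$ and with every middle term
equal to $k(E/H)$. Since $k(E/H)\otimes A=\Ind_H^E\Res_HA=0$, the class $y$
acts invertibly on $\tH^*(E,A)$. In particular, the dimensions of the
spaces $\tH^n(E,A)$ are bounded. The dimensions of the homogeneous
components of $S$ are unbounded, so $\mathfrak a(A)\neq0$.

By Theorem~\ref{thm:ramzi}, we may regard $A$ as an $E_\infty$-ring. The
homomorphism $H^*(E,k)\to\tH^*(E,A)$ is then induced by a morphism of
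$E_\infty$-algebras over $\F_p$,
\[
 C^*(BE;\F_p)\otimes_{\F_p}k\longrightarrow
 \operatorname{map}_{\StMod(kE)}(k,A).
\]
It therefore commutes with the Steenrod operations $P^i$ of such algebras
\cite{May1970}, where $P^i$ means $\mathrm{Sq}^i$ if $p=2$. On
$H^*(E,\F_p)$ these are the usual operations. On $k$, the operation $P^0$
is the $p$th power map and the others vanish. The Cartan formula gives
\[
 P^i(\lambda f)=\lambda^pP^i(f)
 \qquad(\lambda\in k,\ f\in\F_p[y_1,\dots,y_r]).
\]
Hence $S$ and $\mathfrak a(A)$ are stable under every $P^i$.

The operation $P^0$ raises the coefficients of a polynomial to their $p$th
powers. By the uniqueness of reduced echelon bases, a finite-dimensional
subspace of $S$ stable under this map is spanned by polynomials over
$\F_p$. Thus $\mathfrak a(A)\cap\F_p[y_1,\dots,y_r]$ is a nonzero
homogeneous ideal. It is stable under the total operation $\sum_iP^i$,
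which sends $y_j$ to $y_j+y_j^p$. By Lemma~\ref{lem:serre}, it contains a
product of nonzero linear forms. This product is both zero and invertible
in $\tH^*(E,A)$. So the unit of $A$ is zero and $A=0$, a contradiction.
\end{proof}

\subsection{Fixed points and support}

\begin{proposition}\label{prop:support}
Let $B\in\Sep(E)$, and suppose that $X_B(C)^E\neq\varnothing$ for some
subgroup $C$ of order $p$. Then the thick tensor ideal generated by $B$
contains $k$.
\end{proposition}

\begin{proof}
Set $\Gamma=E/C$. This group acts on the ring $k(E/C)$ by translations. Let
$R=k(E/C)^{h\Gamma}$ be the $E_\infty$-ring of homotopy fixed points in
$\StMod(kE)$. By Theorem~\ref{thm:ramzi}, the space of morphisms $B\to R$
is $X_B(C)^{h\Gamma}=X_B(C)^E$. Hence there is a ring morphism $B\to R$.

We claim that the unit gives an isomorphism $M\to M\otimes R$ for every $M$
in the thick subcategory generated by $k(E/C)$. It suffices to take
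$M=k(E/C)$. This object is dualisable, so
$M\otimes R=(M\otimes M)^{h\Gamma}$, with $\Gamma$ acting on the second
factor. As an object with $\Gamma$-action, $M\otimes M$ is coinduced from
$M$. This proves the claim.

Suppose that $f\in\mathfrak a(B)$ is homogeneous and nonzero. Then $f$ maps
to zero in $\tH^*(E,R)$, so $f\otimes1_R=0$. By the claim, $f\otimes1_M=0$
for every $M$ as above.

Choose the $y_i$ so that $y_2,\dots,y_r$ are inflated from $\Gamma$, and
let $m$ exceed the degree of $f$. In $D^b(k\Gamma)$, form the tensor
product of the cones of the morphisms $y_i^m$ with target $k$, for
$2\leq i\leq r$. It has trivial support and is therefore a perfect complex.
Its inflation $M$ to $E$ thus lies in the thick subcategory generated by
$k(E/C)$. Since $H^*(E,k)$ is free over $S$,
\[
 H^*(E,M)=H^*(E,k)/(y_2^m,\dots,y_r^m).
\]
Here $fy_1^N\neq0$ for every $N$. In large degrees $H^*(E,M)$ agrees with
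$\tH^*(E,M)$, and this contradicts $f\otimes1_M=0$.

Hence $\mathfrak a(B)=0$. An element of $S$ that annihilates the identity
of $B$ also annihilates its unit, so $B$ has full support variety. The
assertion follows from the classification of thick tensor ideals by
supports \cite{BCR1997}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:elementary}}

\begin{proof}
Injectivity is part of Lemma~\ref{lem:points}. We prove surjectivity by
induction on $r$, the case $r=1$ being clear. Let $x\in X_A(C)^E$. After
passing to a direct factor, we may assume that $A$ is indecomposable as a
ring.

We first show that $E$ acts trivially on $X_A(C_1)$ for every subgroup
$C_1$ of order $p$. Suppose that some $y\in X_A(C_1)$ has stabiliser $H<E$.
Then $C_1\leq H$, and by induction $y$ extends to $\widetilde y\in X_A(H)$.
The conjugates of $\widetilde y$ under $E/H$ are distinct, because their
restrictions to $C_1$ are distinct. By Lemma~\ref{lem:points}, they remain
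distinct on every nontrivial subgroup of $H$. So $h_{E/H}\to X_A$ is
injective, and Lemma~\ref{lem:transfer} gives $A\cong k(E/H)$. Then
$X_A(C)^E$ is empty by \eqref{eq:permutation}, a contradiction.

Let $n\geq1$ be the maximum of $|X_A(C_1)|$ over the subgroups $C_1$ of
order $p$, and set $B=A^{[n]}$. By Lemma~\ref{lem:tower} and
Proposition~\ref{prop:detection}, we have $A^{[n+1]}=0$. Hence
$A\otimes B\cong B^{\times n}$. This decomposition is defined by
idempotents, so it also holds for the corresponding $E_\infty$-algebras
over $B$. For a subgroup $C_1$ attaining the maximum, the set $X_B(C_1)$ is
nonempty and $E$ acts trivially on it. By Proposition~\ref{prop:support},
the hypotheses of Theorem~\ref{thm:mathew}(ii) hold. As $A$ is
indecomposable, it follows that $A\cong k$. Thus $x$ extends to $E$.
\end{proof}

\section{Arbitrary finite groups}\label{sec:general}

In this section we prove Theorem~\ref{thm:classification}.

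\subsection{The local set of a separable ring}

\begin{proposition}\label{prop:local}
For every $A\in\Sep(G)$, the functor $X_A$ is a local $G$-set.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:points}, only the surjectivity in \eqref{eq:local}
remains to be proved. Let $1\neq Q\trianglelefteq P$ and $x\in X_A(Q)^P$.
We may assume that $G=P$. Choose $Z\leq Q\cap Z(P)$ of order $p$, and set
$z=x|_Z$. Then $P$ fixes $z$.

Let $E\leq P$ be nontrivial and elementary abelian. Then $EZ$ is elementary
abelian, so $z$ has a unique extension to $EZ$ by
Theorem~\ref{thm:elementary}. Let $z_E\in X_A(E)$ be the restriction of
this extension. By uniqueness, the family $(z_E)_E$ is compatible with
inclusions and with conjugation in $P$. By Theorems~\ref{thm:ramzi} and
\ref{thm:mathew}(i),
\[
 X_A(P)=\lim_{P/E}X_A(E).
\]
So there is $y\in X_A(P)$ with $y|_E=z_E$ for all $E$. In particular,
$y|_Z=x|_Z$, and Lemma~\ref{lem:points} gives $y|_Q=x$.
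\end{proof}

\subsection{Groups of prime power order}

The following lemma uses the familiar argument with maximal intersections
of $p$-subgroups.

\begin{lemma}\label{lem:orbits}
Let $P$ be a $p$-group. Every local $P$-set $X$ is a finite disjoint union
of local $P$-sets of the form $h_{P/Q}$ with $Q\neq1$.
\end{lemma}

\begin{proof}
All subgroups of $P$ are subnormal, so the restriction maps of $X$ are
injective. We may assume that $X$ is nonempty. Choose $Q$ of largest order
with $X(Q)\neq\varnothing$, and let $x\in X(Q)$. We claim the following.
\begin{itemize}
\item[$(*)$] If $x_1\in X(Q_1)$ agrees with $x$ on a nontrivial subgroup of
$Q\cap Q_1$, then $Q_1\leq Q$.
\end{itemize}
Take a counterexample for which $T=Q\cap Q_1$ has largest order. Then
$x|_T=x_1|_T$ by injectivity. We have $T<Q_1$, and also $T<Q$ by the choice
of $Q$. Let $T^+$ be the stabiliser of $x|_T$ in $N_P(T)$. It contains both
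$N_Q(T)$ and $N_{Q_1}(T)$. By \eqref{eq:local}, $x|_T$ extends to an
element of $X(T^+)$. Since $Q\cap T^+\geq N_Q(T)>T$, this element is not a
counterexample, so $T^+\leq Q$. But then
$T<N_{Q_1}(T)\leq Q\cap Q_1=T$. This proves $(*)$.

Suppose that $gx$ and $x$ agree on a nontrivial subgroup, where $g\in P$.
By $(*)$ and injectivity, $g$ normalises $Q$ and fixes $x$. Then $x$
extends to $Q\langle g\rangle$, so $g\in Q$. Thus the morphism
$h_{P/Q}\to X$ defined by $x$ is injective.

By $(*)$ and its conjugates, an element of $X$ lies in the image of this
morphism as soon as one of its restrictions does. The complement of the
image is therefore a subfunctor, and it again satisfies \eqref{eq:local}.
The result follows by induction on $\sum_T|X(T)|$.
\end{proof}

\begin{proposition}\label{prop:p-group}
Parts \textup{(i)} and \textup{(ii)} of Theorem~\ref{thm:classification}
hold when $G=P$ is a $p$-group.
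\end{proposition}

\begin{proof}
Let $A\in\Sep(P)$. If $X_A$ is empty, then $A=0$ by
Proposition~\ref{prop:detection}. Otherwise Proposition~\ref{prop:local}
and Lemma~\ref{lem:orbits} give an injective morphism $h_{P/Q}\to X_A$ with
$Q\neq1$. By Lemma~\ref{lem:transfer}, $A\cong k(P/Q)\times A_1$ for some
$A_1\in\Sep(P)$. Induction on $\sum_T|X_A(T)|$ proves (ii).

By \eqref{eq:permutation} and Yoneda's lemma,
\[
 \Hom_{\Sep(P)}(A,k(P/Q))=X_A(Q)=\Hom_{\Loc(P)}(X_{k(P/Q)},X_A).
\]
Every separable ring is a product of rings $k(P/Q)$, so $A\mapsto X_A$ is
fully faithful. It is essentially surjective by Lemma~\ref{lem:orbits} and
\eqref{eq:permutation}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:classification}}

\begin{proof}
Part (ii) is contained in Proposition~\ref{prop:p-group}. For (i), we use
Theorem~\ref{thm:ramzi} to regard $\Sep(G)$ as a full subcategory of the
$E_\infty$-rings in $\StMod(kG)$.

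Let $P$ be a Sylow $p$-subgroup of $G$, and let $A$ be an $E_\infty$-ring
with $\Res_PA\in\Sep(P)$. Then $A$ is compact, since it is a summand of
$\Ind_P^G\Res_PA$. By its uniqueness on each subgroup, the element
$\delta\in\tH^0(P,A\otimes A)$ is stable. It is therefore the restriction
of an element of $\tH^0(G,A\otimes A)$. This element satisfies
\eqref{eq:separable}, because $\Res_P$ is faithful. Hence $A\in\Sep(G)$,
and Theorem~\ref{thm:mathew}(i) gives
\[
 \Sep(G)\simeq\lim_{G/Q\in\Orb(G)^{\mathrm{op}}}\Sep(Q).
\]
The slice category of $\Orb(G)$ over $G/Q$ is equivalent to $\Orb(Q)$. A
presheaf on a category is the same as a compatible family of presheaves on
its slices, and each instance of \eqref{eq:local} lies in one slice. So we
also have $\Loc(G)\simeq\lim\Loc(Q)$. The functor $A\mapsto X_A$ commutes
with restriction, and (i) follows from Proposition~\ref{prop:p-group}.

For (iii), let $p=2$, and let $G$ be the group of upper triangular matrices
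in $\operatorname{SL}_3(3)$. It has order $108$. Its diagonal subgroup $P$
is a Sylow $2$-subgroup, with the three pairwise nonconjugate involutions
\[
 s=\operatorname{diag}(-1,-1,1),\qquad t=\operatorname{diag}(1,-1,-1),
 \qquad u=st .
\]
Writing $U_{ij}$ for the root subgroups, we have $C_G(s)=U_{12}P$,
$C_G(t)=U_{23}P$ and $C_G(u)=U_{13}P\cong C_2\times S_3$. In particular,
$C_G(s)$ and $C_G(t)$ generate $G$.

If $Q$ is conjugate to $P$ or to $\langle u\rangle$, let $X(Q)$ be the set
of Sylow $2$-subgroups containing $Q$. For the other subgroups $Q$ of order
$2$, let $X(Q)$ be a single point. With the evident maps this is a local
$G$-set, since a Sylow subgroup normalises no other Sylow subgroup. By (i),
$X\cong X_A$ for some $A\in\Sep(G)$.

Suppose that $A\cong k(Y)$, so that $X\cong h_Y$. The unique point of $Y^P$
is the only point of $Y$ fixed by $s$, and the only one fixed by $t$. It is
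therefore fixed by $C_G(s)$ and $C_G(t)$, and hence by $G$. But $C_G(u)$
acts transitively on the three points of $Y^u\cong X(\langle u\rangle)$.
This contradiction proves (iii).
\end{proof}

\section{Local subgroups and weights}\label{sec:weights}

For a subgroup $Q\leq G$, induction identifies $\stmod(kQ)$, as a tensor
triangulated category, with the category of $k(G/Q)$-modules in
$\stmod(kG)$ \cite{Balmer2015,BDS2015}. Here a triangle of modules is
distinguished when its underlying triangle is. A separable ring $B$
equipped with a ring morphism $k(G/Q)\to B$ is also separable over
$k(G/Q)$, so it corresponds to an object of $\Sep(Q)$.

\subsection{The orbit category}

\begin{definition}
A nonzero indecomposable ring $A\in\Sep(G)$ is \emph{strictly local} if
every morphism $A\to B$ in $\Sep(G)$ that has an $A$-linear retraction also
has a retraction which is a ring morphism.
\end{definition}

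This property is preserved by tensor equivalences.

\begin{proposition}\label{prop:strictly-local}
The functor $G/Q\mapsto k(G/Q)$ is an anti-equivalence from $\Orb(G)$ to
the full subcategory of strictly local rings in $\Sep(G)$.
\end{proposition}

\begin{proof}
The functor is fully faithful by \eqref{eq:permutation}. Let $A=k(G/Q)$
with $G/Q\in\Orb(G)$. The representable functor $h_{G/Q}$ is nonempty and
is not a disjoint union of two nonempty subfunctors. So $A$ is nonzero and
indecomposable by Proposition~\ref{prop:detection}.

Let $A\to B$ have an $A$-linear retraction. By
Theorem~\ref{thm:classification}(ii), this morphism corresponds to the unit
$k\to k(Y)$ for a finite $Q$-set $Y$, and this unit splits in
$\stmod(kQ)$. If $T<Q$, then the composite of the unit $k\to k(Q/T)$ with
any morphism $k(Q/T)\to k$ is a multiple of $|Q:T|$, and so vanishes.
Hence $Y$ has a fixed point. Evaluation at this point is a ring retraction.
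Thus $A$ is strictly local.

Conversely, let $A$ be strictly local, and let $P$ be a Sylow $p$-subgroup
of $G$. The unit $k\to k(G/P)$ splits, so $A\to A\otimes k(G/P)$ has an
$A$-linear retraction. A ring retraction then gives a ring morphism
$k(G/P)\to A$. By Theorem~\ref{thm:classification}(ii), $A$ is induced from
a permutation ring of $P$. It is therefore a product of rings $k(G/Q)$ with
$1\neq Q\leq P$, and there is exactly one factor.
\end{proof}

\subsection{The isomorphism type of a subgroup}

\begin{proposition}\label{prop:isomorphism}
Let $P$ and $P'$ be nontrivial $p$-groups. If there is a tensor equivalence
$F\colon\stmod(kP)\to\stmod(kP')$, then $P\cong P'$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:strictly-local}, $F$ induces an equivalence
$\Orb(P)\to\Orb(P')$. It preserves the orders of subgroups, since the
longest chain of noninvertible morphisms ending at $P/Q$ has length
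$\log_p|Q|-1$. Choose $Z\leq Z(P)$ of order $p$, and write
$F(k(P/Z))\cong k(P'/Z')$. Comparing automorphism groups gives
$P/Z\cong N_{P'}(Z')/Z'$. As $|P'|=|P|$ and $|Z'|=p$, the subgroup $Z'$ is
normal, and hence central. Use this isomorphism to identify $P'/Z'$ with
$\Gamma=P/Z$. Let $c,c'\in H^2(\Gamma,\F_p)$ be the classes of the central
extensions $P$ and $P'$.

Set $B=k(P/Z)$. The tensor powers of the fibre of the unit $k\to B$ define
the $B$-based Adams spectral sequence, both in $D^b(kP)$ and in
$\stmod(kP)$. Its second page is the cohomology of the Amitsur complex
$s\mapsto\Hom(k,B^{\otimes(s+1)}[t])$, and this description is natural for
exact tensor functors. The action of $\Gamma$ identifies $B^{\otimes(s+1)}$
with $\prod_{\Gamma^s}B$. Hence
\[
 E_2^{s,t}=H^s\bigl(\Gamma,\Hom(k,B[t])\bigr).
\]
In $D^b(kP)$ this is the Lyndon--Hochschild--Serre spectral sequence, so
the image of $d_2\colon E_2^{0,1}\to E_2^{2,0}=H^2(\Gamma,k)$ is $kc$. The
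functor $D^b(kP)\to\stmod(kP)$ is bijective on the rows $t=0$ and $t=1$,
because $H^t(Z,k)=\tH^t(Z,k)$ in these degrees. The image of $d_2$ in the
stable category is therefore also $kc$.

On $H^2(\Gamma,k)$, the functor $F$ acts through the automorphism that it
induces on the field $k=\End(k)$. This fixes $c$, so $kc=kc'$. Thus $c'$ is
a multiple of $c$ by an element of $\F_p^\times$, and $P\cong P'$.
\end{proof}

\subsection{Weight modules}

We regard a weight as a pair $(Q,V)$, where $Q$ is a $p$-subgroup and $V$
is a simple projective $k[N_G(Q)/Q]$-module. Its inflation to $N_G(Q)$ has
vertex $Q$ and trivial source. Let $W(Q,V)$ be its Green correspondent in
$G$. This module determines the conjugacy class of $(Q,V)$, and lies in the
block to which the weight belongs \cite{Alperin1987}.

\begin{lemma}\label{lem:weights}
Let $A=k(G/Q)$ with $G/Q\in\Orb(G)$, and identify its group of ring
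automorphisms with $\Gamma=N_G(Q)/Q$. Let $\varepsilon\in k\Gamma$ be an
idempotent such that $V=k\Gamma\varepsilon$ is simple. Then $W(Q,V)$ is the
only indecomposable summand of $A\varepsilon$ in $\stmod(kG)$ that is not a
summand of any strictly local ring admitting a noninvertible ring morphism
from $A$.
\end{lemma}

\begin{proof}
We have $A\varepsilon\cong\Ind_{N_G(Q)}^GV$. By the Green correspondence,
this is the direct sum of $W(Q,V)$ and trivial source modules whose
vertices are conjugate to proper subgroups of $Q$. Each nonprojective
module of the latter kind is a summand of $k(G/T)$ for some $1\neq T<Q$.
The module $W(Q,V)$ is not, since it has vertex $Q$. By
Proposition~\ref{prop:strictly-local}, these rings $k(G/T)$ are exactly
the rings described in the statement.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:AR}}

\begin{proof}
The functor $F$ and its inverse preserve strictly local rings, so
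Proposition~\ref{prop:strictly-local} gives part (i). Taking automorphism
groups gives $N_G(Q)/Q\cong N_{G'}(Q')/Q'$. Passing to modules over
$k(G/Q)$ and $k(G'/Q')$ gives a tensor equivalence
$\stmod(kQ)\to\stmod(kQ')$. Hence $Q\cong Q'$ by
Proposition~\ref{prop:isomorphism}. This proves (ii).

The category $\stmod(kG)$ is the product of the stable categories of the
blocks of positive defect. Each factor is indecomposable as a triangulated
category, since it is generated by its simple modules and these are linked
by nonsplit extensions. Thus $F$ induces a bijection $b\mapsto b'$ between
these blocks. Every weight of such a block has a nontrivial subgroup.

Since $F$ is monoidal, it is semilinear with respect to the automorphism
that it induces on $k=\End(k)$. It therefore gives a ring isomorphism
\[
 k[N_G(Q)/Q]\longrightarrow k[N_{G'}(Q')/Q'],
 \qquad\varepsilon\longmapsto\varepsilon',
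\]
compatible with the actions on $k(G/Q)$ and $k(G'/Q')$. An idempotent
$\varepsilon$ generates a simple module $V$ if and only if $\varepsilon'$
generates a simple module $V'$. In that case Lemma~\ref{lem:weights} gives
$F(W(Q,V))\cong W(Q',V')$. The same argument applies to the inverse of $F$.
We obtain a bijection between the classes of weights with nontrivial
subgroup, and it sends $\Alp(b)$ onto $\Alp(b')$. This proves (iii).

Finally, under the hypothesis of Corollary~\ref{cor:AR},
\[
 |\IBr(b)|=|\Alp(b)|=|\Alp(b')|=|\IBr(b')|. \qedhere
\]
\end{proof}

\end{document}
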